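\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\dist}{dist}
\newcommand{\iso}{\cong}
\newcommand{\integer}{\mathbb{Z}}
\newcommand{\rational}{\mathbb{Q}}
\newcommand{\real}{\mathbb{R}}
\newcommand{\complex}{\mathbb{C}}
\newcommand{\GG}{\mathbf{G}}
\newcommand{\EE}{\mathbf{E}}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[equation]{Remark}
\newtheorem{rems}[equation]{Remarks}
\newtheorem{notation}[equation]{Notation}
\newtheorem{defn}[equation]{Definition}

\begin{document}

\title[Volume-preserving $C^0$ actions of arithmetic groups]{Volume-preserving $C^0$ actions of arithmetic groups on low-dimensional manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

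\begin{abstract}
We prove that Zimmer's conjecture on volume-preserving actions is false for actions by homeomorphisms. A finite-index subgroup of $\EE_8(\integer)$ has a faithful, ergodic, volume-preserving action on the sphere of dimension~$132$, although the conjecture predicts that all such actions are finite below dimension~$248$. More generally, if $\Lambda$ is a lattice in a noncompact, linear, semisimple Lie group whose symmetric space has dimension~$N$, then a finite-index subgroup of~$\Lambda$ has such an action on the sphere of dimension $N + 4$.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a connected, simple Lie group with finite center and real rank at least two, and let $n(G)$ be the smallest dimension of a nontrivial real representation of its Lie algebra. Zimmer's conjecture predicts that every volume-preserving action of a lattice in~$G$ on a compact manifold of dimension less than $n(G)$ preserves a Riemannian metric. (If the lattice is not cocompact, this forces the action to factor through a finite group. See \cite{Fisher} and \cite[Conj.~1.2]{BFH}.) For $C^\infty$ actions, many cases are proved in \cite{ABZ,BFH,BFH-nonuniform}, and the general case is the subject of the recent preprint \cite[Thm.~1.6]{PropertyT}. It has been asked whether differentiability is needed at all (see \cite[\S1]{BFH} and \cite{Weinberger}). We show that it is: the conjecture fails for $C^0$~actions, that is, for actions by homeomorphisms. Here is an example, in which $\EE_8$ is the Chevalley group of type~$E_8$, so $n \bigl( \EE_8(\real) \bigr) = 248$.

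\begin{thm} \label{E8Acts}
A finite-index subgroup of\/ $\EE_8(\integer)$ has a faithful, ergodic, volume-preserving $C^0$~action on the sphere of dimension\/~$132$.
\end{thm}

\begin{rem}
Earlier work on the $C^0$ conjecture established nonexistence of actions on particular manifolds, such as circles, tori, and spheres (see \cite{BridsonVogtmann,Weinberger} and the survey~\cite{Ye}). If the volume is ignored, then actions in the range of Theorem~\ref{E8Acts} are easy to find. For instance, $\EE_8(\integer)$ acts on the one-point compactification~$S^{128}$ of its symmetric space. However, the only invariant probability measure for that action is the point mass at infinity. The $C^0$~actions that are obtained by blowing up an infinite orbit, as in \cite{GonenCohen}, cannot preserve a volume either.
\end{rem}

We will deduce Theorem~\ref{E8Acts} from a general result that realizes profinite actions on spheres.

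\begin{thm} \label{MAIN}
Assume:
	\begin{enumerate} \renewcommand{\theenumi}{\alph{enumi}}
	\item $\Gamma$ is a group that acts freely and properly discontinuously on\/~$\real^N$, where $N \ge 2$,
	\item $K$ is an infinite, metrizable, profinite group that contains\/~$\Gamma$ as a dense subgroup, and $q$~is the smallest prime that divides the index of an open subgroup of~$K$, and
	\item \label{MAIN-d}
	$d$ is an integer, such that $\displaystyle d \ge N + 3 + \frac{N-1}{q-1}$.
	\end{enumerate}
Then\/ $\Gamma$ has a volume-preserving $C^0$~action on~$S^d$ that is measurably isomorphic\/ {\upshape(}a.e.{\upshape)} to the action of\/~$\Gamma$ on~$K$ by translations. In particular, the action is faithful and ergodic. It does not preserve any metric that induces the topology of~$S^d$.
\end{thm}

For a lattice, the prime~$q$ can be made as large as desired, and we obtain:

\begin{cor} \label{Lattices}
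Let $\Lambda$ be a lattice in a connected, noncompact, linear, semisimple Lie group~$G$, and let $N$ be the dimension of the symmetric space of~$G$. If $d \ge N + 4$, then a finite-index subgroup of~$\Lambda$ has a faithful, ergodic, volume-preserving $C^0$~action on~$S^d$ that preserves no Riemannian metric.
\end{cor}

\begin{rem}[lattices with torsion] \label{torsion}
It is not necessary to pass to a subgroup of finite index if we do not insist on a sphere. Namely, $\Lambda$ itself has a faithful, ergodic, volume-preserving $C^0$~action on some closed, connected manifold of dimension~$d$. This is proved in Remark~\ref{TorsionPf}.
\end{rem}

\begin{rems} \ 
	\begin{enumerate}
	\item Corollary~\ref{Lattices} contradicts the $C^0$ conjecture whenever $N + 4 < n(G)$. So it yields a counterexample for every commensurability class of lattices (cocompact or not) in each of the following groups of higher rank. (See \cite{Tits} for their representations.)
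	$$ \begin{array}{c|cccccc}
	G & E_{8(8)} & E_{8(-24)} & E_8(\complex) & E_{7(-5)} & E_{6(2)} & E_{6(-14)} \\ \hline
	N + 4 & 132 & 116 & 252 & 68 & 44 & 36 \\
	n(G) & 248 & 248 & 496 & 112 & 54 & 54
	\end{array} $$
	The first column is Theorem~\ref{E8Acts}.

	\item Zimmer \cite[Cors.~1.3 and~1.5]{Zimmer} proved that low-dimensional, smooth, volume-preserving actions of groups such as $\EE_8(\integer)$ are measurably profinite. This is the starting point of the theorem of Morris and Zimmer \cite{MorrisZimmer} on actions of $\GG(\rational)$. Our examples have precisely this measurable form. Thus, no argument that uses only continuity can pass from Zimmer's measurable conclusion to finiteness of the action of $\GG(\integer)$.

	\item Condition~(\ref{MAIN-d}) of Theorem~\ref{MAIN} always holds when $d \ge 2N + 2$. Hence, every residually finite group that acts freely and properly discontinuously on a Euclidean space has a faithful, volume-preserving $C^0$~action on a sphere.

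	\item Our method does not reach below the dimension of the symmetric space. Therefore it does not settle the $C^0$ conjecture for $\SL(n,\integer)$, or the version of the conjecture that has no invariant volume. It also does not apply to the groups $\GG(\rational)$ of \cite{MorrisZimmer}, because they do not act properly on any Euclidean space.

	\item The proof has three steps. We embed finite covers of $\Gamma \backslash \real^N$ in a trivial vector bundle of small rank, we use these embeddings to plant~$K$ in an action on~$S^d$, and then we spread the Haar measure of~$K$ over the whole sphere. The problem in the first step is classical \cite{CohenLusk,Hansen}, and the splitting of homotopy groups that we use there is a standard device (cf.~\cite{KupersMiller}). The second step is a variant of the Alexander trick. The third is a $C^0$ form of the Anosov--Katok method of approximation by conjugation~\cite{AnosovKatok}. For a single transformation, much stronger realization theorems are known \cite{BCL,LindThouvenot}.
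	\end{enumerate}
\end{rems}

\section{Proof of Theorem~\ref{MAIN}}

Let $\Gamma$, $N$, $K$, $q$, and~$d$ be as in Theorem~\ref{MAIN}. Note that $\Gamma$ is countable. All actions are by homeomorphisms.

\begin{notation} \ 
	\begin{enumerate}
	\item $Y = \real^N$, with the given action of~$\Gamma$.
	\item $m = d - N - 1$. By assumption, we have
		\begin{equation} \label{mBound}
		m \ge 3 \quad \text{and} \quad N - 1 \le (q-1)(m-2) .
		\end{equation}
	\item $H = \real^m \times [0,\infty)$, so $Y \times H$ is a closed half-space in~$\real^d$.
	\item $B = (Y \times H) \cup \{\infty\}$ is the one-point compactification. This is a closed $d$-ball, with boundary $\partial B = (Y \times \partial H) \cup \{\infty\}$. The \emph{standard action} of~$\Gamma$ on~$B$ is defined by $g(y,h) = (gy,h)$ and $g \infty = \infty$.
	\item $K = K_0 \supsetneq K_1 \supsetneq \cdots$ is a sequence of open, normal subgroups of~$K$ whose intersection is trivial, and $\Gamma_j = \Gamma \cap K_j$. So $K = \varprojlim \Gamma/\Gamma_j$, and every prime divisor of $|\Gamma_j/\Gamma_{j+1}|$ is at least~$q$.
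	\item If $X$ is a $\Gamma_j$-space, then $\Gamma \times_{\Gamma_j} X$ is the induced $\Gamma$-space. When the action on~$X$ is the restriction of an action of~$\Gamma$, the map $[g,x] \mapsto (gx, g\Gamma_j)$ identifies this with $X \times \Gamma/\Gamma_j$, with the diagonal action.
	\end{enumerate}
\end{notation}

The first step is a fact about configuration spaces. For any finite set~$A$, let $F(A)$ be the space of injective maps from~$A$ to~$\real^m$. Since $m \ge 3$, this space is simply connected, so we may ignore basepoints in its homotopy groups.

\begin{lem} \label{Induced}
Let $Q$ be a finite group whose order has no prime divisor less than~$q$, and let $Q$ act on $F(Q)$ by $(c x)_a = x_{c^{-1}a}$. If\/ $2 \le i \le N - 1$, then $\pi_i \bigl( F(Q) \bigr)$ is a direct sum of subgroups that are freely permuted by~$Q$. Therefore $H^{i+1} \bigl( Q; \pi_i(F(Q)) \bigr) = 0$.
\end{lem}

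\begin{proof}
For $A' \subseteq A$, the restriction map $F(A) \to F(A')$ is a fibration \cite{FadellNeuwirth}. It has a section that inserts the missing points far away. More precisely, fix an injective map $z \colon A \smallsetminus A' \to \{\, w \in \real^m : |w| \ge 1 \,\}$, and extend $x \in F(A')$ by the map $\bigl( 1 + \sum_a |x_a| \bigr) z$. The space of choices for~$z$ is connected, so the homotopy class of the section is well defined.

For $A \subseteq Q$, let $E_A$ be the endomorphism of $\pi = \pi_i \bigl( F(Q) \bigr)$ that is obtained by restricting to~$A$ and then applying the section. Inserting distant points in two stages is homotopic to inserting them all at once, so $E_A E_{A'} = E_{A \cap A'}$. Hence, the maps $e_a = E_{Q \smallsetminus \{a\}}$ are commuting idempotents, and we have
	$$ \pi = \bigoplus_{A \subseteq Q} \pi_A,
	\quad \text{where} \quad
	\pi_A = \Bigl( \prod_{a \in A} (1 - e_a) \Bigr) E_A \, \pi .$$
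Also, $c \, \pi_A = \pi_{cA}$ for $c \in Q$, and $\pi_\emptyset = 0$. The order of the stabilizer of a subset~$A$ divides~$|A|$, so $Q$ acts freely on the collection of subsets with $0 < |A| < q$. Thus, it suffices to show that $\pi_A = 0$ whenever $|A| \ge q$.

Each element of~$\pi_A$ is the image of a class $\xi \in \pi_i \bigl( F(A) \bigr)$ that dies under restriction to $A \smallsetminus \{a\}$, for every $a \in A$. Fix $a_0 \in A$. The fiber of $F(A) \to F \bigl( A \smallsetminus \{a_0\} \bigr)$ is the complement of $|A| - 1$ points in~$\real^m$. This is homotopy equivalent to a wedge~$W$ of copies of~$S^{m-1}$, indexed by $A \smallsetminus \{a_0\}$. Since all of these fibrations have sections, the homotopy groups of their fibers inject into those of the total spaces. Therefore $\xi \in \pi_i(W)$, and $\xi$ dies when any one of the spheres of~$W$ is collapsed to a point.

Hilton's Theorem \cite{Hilton} states that
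	$$ \pi_i(W) = \bigoplus_w \, w \circ \pi_i \bigl( S^{\ell(w)(m-2) + 1} \bigr) ,$$
where $w$ ranges over the basic Whitehead products of the spheres of~$W$, and $\ell(w)$ is the number of factors in~$w$. Collapsing a sphere kills the summands that involve it, and is injective on the sum of the others. So $\xi$ is in the sum of the summands that involve every sphere. For these, we have $\ell(w) \ge |A| - 1 \ge q - 1$, so (\ref{mBound}) implies $\ell(w)(m-2) + 1 > i$. Hence $\xi = 0$.

The vanishing of cohomology now follows from Shapiro's Lemma.
\end{proof}

\begin{cor} \label{Braid}
For each~$j$, there are continuous maps $f_a \colon Y \to \real^m$, indexed by $a \in \Gamma_j/\Gamma_{j+1}$, such that, for all $y \in Y$ and $g \in \Gamma_j$, we have
	$$ f_{ga}(gy) = f_a(y), \qquad \text{and} \qquad \text{$f_a(y) \neq f_b(y)$ if $a \neq b$} .$$
\end{cor}

\begin{proof}
Let $Q = \Gamma_j/\Gamma_{j+1}$. We need a $Q$-equivariant map $\Gamma_{j+1} \backslash Y \to F(Q)$. Since $\Gamma_{j+1} \backslash Y$ is a principal $Q$-bundle over a manifold of dimension~$N$, it has an equivariant map to the $N$-skeleton of a contractible, free $Q$-complex. The obstructions to finding an equivariant map from that skeleton to the simply connected space $F(Q)$ lie in the groups $H^{i+1} \bigl( Q; \pi_i(F(Q)) \bigr)$, for $2 \le i \le N - 1$ \cite[\S II.3]{tomDieck}. These vanish, by Lemma~\ref{Induced}.
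\end{proof}

In the second step, we will need to keep track of paths that the group does not stretch.

\begin{defn}
Suppose a group~$\Gamma$ acts on a compact metric space~$X$. A path $\alpha \colon [0,1] \to X$ is \emph{uniform} if the family $\{\, g \circ \alpha : g \in \Gamma \,\}$ is equicontinuous.
\end{defn}

Translates, reverses, and concatenations of uniform paths are uniform, and so are their images under continuous, equivariant maps. Also, a path that is uniform for a subgroup of finite index is uniform for the whole group.

The following lemma modifies the standard action in the interior of~$B$, so that it permutes a collection of smaller copies of~$B$.

\begin{lem} \label{Plug}
Fix~$j$, and let $Q = \Gamma_j/\Gamma_{j+1}$. There is an action of\/~$\Gamma_j$ on~$B$ with the following properties. {\upshape(}We write $B_j$ for the ball with this new action.{\upshape)}
	\begin{enumerate}
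	\item \label{Plug-bdry}
	The action on~$\partial B_j$ is standard.
	\item \label{Plug-balls}
	There is a\/ $\Gamma_j$-equivariant embedding $\iota$ of $B \times Q$ into the interior of~$B_j$, where $B \times Q$ has the diagonal action\/ {\upshape(}standard on~$B${\upshape)}. Its image may be taken to lie in any given nonempty, open subset of the ball.
	\item \label{Plug-free}
	Let $P_j = B_j \smallsetminus \iota \bigl( (B \smallsetminus \partial B) \times Q \bigr)$. Then\/ $\Gamma_j$ acts freely on the complement of a finite union of arcs in~$P_j$.
	\item \label{Plug-path}
	Every point of~$P_j$ is joined to~$\infty$ by a uniform path in~$P_j$.
	\end{enumerate}
\end{lem}

\begin{proof}
Let $f_a$ be as in Corollary~\ref{Braid}, and let $r(y) = \frac13 \min_{a \neq b} |f_a(y) - f_b(y)|$. This function is continuous, positive, and $\Gamma_j$-invariant. Fix a homeomorphism of~$H$ with $D^m \times [1,\infty)$, where $D^m$ is the closed unit disk. Using this to provide coordinates in the domain, define $\eta_a \colon Y \times H \to Y \times H$ by
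	$$ \eta_a(y,u,t) = \bigl( y, \, f_a(y) + r(y) u, \, t \bigr)
	\qquad \text{for $y \in Y$, $u \in D^m$, $t \ge 1$} .$$
This is a proper embedding, so it extends to an embedding $\eta_a \colon B \to B$ that fixes~$\infty$. The balls $\eta_a(B)$ meet each other (and meet~$\partial B$) only at~$\infty$. For the standard action, we have
	\begin{equation} \label{etaEquivariant}
	g \, \eta_a(b) = \eta_{ga}(g b) \qquad \text{for $g \in \Gamma_j$ and $b \in B$} .
	\end{equation}

Since $B$ is a ball, we may write it as the union of a collar $\partial B \times [0,1]$ and a smaller copy~$B'$ of~$B$, where $\partial B = \partial B \times \{0\}$ and $\partial B' = \partial B \times \{1\}$. Let $*$ be the action on~$B$ that is standard on~$B'$, and is given on the collar by $g * (b,s) = (gb,s)$. Now define the action on~$B_j$ by
	$$ g \cdot \eta_a(b) = \eta_{ga}(g * b) $$
on the balls $\eta_a(B)$, and let it be standard on the compact set
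	$$ C = B \smallsetminus \bigcup_{a \in Q} \eta_a(B \smallsetminus \partial B) .$$
Since $*$ is standard on~$\partial B$, we see from (\ref{etaEquivariant}) that the definitions agree where they overlap. So this is an action by homeomorphisms.

(\ref{Plug-bdry}) We have $\partial B \subseteq C$.

(\ref{Plug-balls}) Let $\iota$ map $B \times \{a\}$ to $\eta_a(B')$, by using the identification of~$B$ with~$B'$. These balls are disjoint, and are in the interior of~$B_j$, because $B'$ is disjoint from~$\partial B$. To move them into a given open set, conjugate the action by a homeomorphism of the ball that is the identity on the boundary. This does not affect the other conclusions.

(\ref{Plug-free}) The set $P_j$ is the union of~$C$ and the collars $\eta_a \bigl( \partial B \times [0,1] \bigr)$. Since $\Gamma_j$ acts freely on~$Y$, it acts freely on the complement of the arcs $\eta_a \bigl( \{\infty\} \times [0,1] \bigr)$.

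(\ref{Plug-path}) For $b \in \partial B$, the path $s \mapsto \eta_a(b,s)$ is uniform, so every point of~$P_j$ is joined to~$C$ by a uniform path. Now let $(y,w,t) \in C$, with $w \in \real^m$ and $t \ge 0$. Decrease $t$ to~$0$, and then move $w$ to infinity along a ray. This defines a path~$\alpha$ in~$C$ that ends at~$\infty$, and lies in $\bigl( \{y\} \times H \bigr) \cup \{\infty\}$. Since the action on~$Y$ is properly discontinuous, each neighborhood of~$\infty$ contains all but finitely many translates of~$\alpha$. So $\alpha$ is uniform.
\end{proof}

Iterating the lemma produces a copy of~$K$:

\begin{prop} \label{Model}
There is an action of\/~$\Gamma$ on~$S^d$, such that
	\begin{enumerate}
	\item \label{Model-K} $K$ has a\/ $\Gamma$-equivariant embedding in~$S^d$,
	\item \label{Model-fix} the fixed-point set of each nontrivial element of\/~$\Gamma$ is contained in a finite union of arcs, and
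	\item \label{Model-path} any two points of~$S^d$ are joined by a uniform path.
	\end{enumerate}
\end{prop}

\begin{proof}
We construct actions~$\sigma_j$ of~$\Gamma$ on~$S^d$, together with embeddings
	$$ \iota_j \colon \Gamma \times_{\Gamma_j} B \iso B \times \Gamma/\Gamma_j \to S^d $$
that are equivariant for~$\sigma_j$. The components of the image of~$\iota_j$ will be called the \emph{balls of level~$j$}. To begin, regard $S^d$ as the double of~$B$, let $\sigma_0$ be the double of the standard action, and let $\iota_0$ be the inclusion of the northern hemisphere.

Suppose $\sigma_j$ and~$\iota_j$ have been defined. A choice of representatives for the cosets of~$\Gamma_j$ determines a homeomorphism from $\Gamma \times_{\Gamma_j} B_j$ to $\Gamma \times_{\Gamma_j} B$. By Lemma~\ref{Plug}(\ref{Plug-bdry}), it is equivariant on the boundary. Hence, we obtain an action~$\sigma_{j+1}$ by transporting the action on $\Gamma \times_{\Gamma_j} B_j$ to the union of the balls of level~$j$, and keeping $\sigma_j$ everywhere else. The embedding of Lemma~\ref{Plug}(\ref{Plug-balls}) induces an equivariant embedding~$\iota_{j+1}$ of
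	$$ \Gamma \times_{\Gamma_j} (B \times \Gamma_j/\Gamma_{j+1}) \iso B \times \Gamma/\Gamma_{j+1} .$$
The balls of level $j + 1$ lie in the interiors of the balls of level~$j$, and we may arrange that their diameters are less than $1/(j+1)$.

For all $k \ge j$, the homeomorphism $\sigma_k(g)$ agrees with $\sigma_j(g)$ outside the balls of level~$j$, and permutes these balls in the same way that $g$ permutes $\Gamma/\Gamma_j$. Therefore $\sigma_k(g)$ converges uniformly to a continuous map~$\sigma(g)$. Uniform limits respect composition, so $\sigma$ is an action.

(\ref{Model-K}) The set of points that are in a ball of every level is equivariantly homeomorphic to $\varprojlim \Gamma/\Gamma_j = K$.

(\ref{Model-fix}) The sphere is the union of~$K$, the southern hemisphere, and the invariant sets $\Gamma \times_{\Gamma_i} P_i$. If $g$ is nontrivial, then $g \notin \Gamma_j$ for some~$j$. Since $\Gamma_j$ is normal, $g$~has no fixed point in any ball of level~$j$. In the southern hemisphere, it fixes only~$\infty$. So the conclusion follows from Lemma~\ref{Plug}(\ref{Plug-free}), applied to $P_0, \ldots, P_{j-1}$.

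(\ref{Model-path}) We join each point to the point~$\infty$ on the equator. In the southern hemisphere, use a ray in $\{y\} \times H$, as in the proof of Lemma~\ref{Plug}. Any point in a copy of~$P_j$ is joined by a uniform path to the point~$\infty$ of that copy, which belongs to a copy of~$P_{j-1}$ if $j \ge 1$. By induction, this takes care of all points that are not in~$K$.

Now let $x \in K$, and let $x_j$ be the point~$\infty$ of the ball of level~$j$ that contains~$x$. There is a uniform path from $x_j$ to~$x_{j+1}$ in this ball. Parametrize it by $[1 - 2^{-j}, 1 - 2^{-j-1}]$, and concatenate, to obtain a path~$\alpha$ from $x_0$ to~$x$. For each $j \ge 1$, the restriction of~$\alpha$ to $[0, 1 - 2^{-j}]$ is uniform, and every translate of the remainder of~$\alpha$ lies in a ball of level~$j$, so it has diameter less than~$1/j$. Hence $\alpha$ is uniform.
\end{proof}

The action of Proposition~\ref{Model} preserves the Haar measure on~$K$, but this measure is concentrated on a Cantor set. The third step replaces it with a volume. This step is valid for any countable group.

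\begin{prop} \label{Spread}
Suppose a countable group\/~$\Gamma$ acts on a closed, connected Riemannian manifold~$M$ of volume\/~$1$, with $\dim M \ge 3$. Assume:
	\begin{enumerate} \renewcommand{\theenumi}{\alph{enumi}}
	\item $\nu$ is a\/ $\Gamma$-invariant Borel probability measure on~$M$ that has no atoms,
	\item the fixed-point set of each nontrivial element of\/~$\Gamma$ has topological dimension at most\/~$1$, and
	\item there is a point~$x$ in the support of~$\nu$, with trivial stabilizer, that is joined to every point of~$M$ by a uniform path.
	\end{enumerate}
Then\/ $\Gamma$ has a volume-preserving $C^0$~action on~$M$ that is measurably isomorphic\/ {\upshape(}a.e.{\upshape)} to the given action on $(M,\nu)$.
\end{prop}

The next two lemmas assume the hypotheses of this proposition. We use the same letter for a path and its image.

\begin{lem} \label{Arc}
Let $F$ be a finite subset of\/~$\Gamma$. Any path~$\alpha$ that starts at~$x$ can be uniformly approximated by a smooth embedding $\beta \colon [0,1] \to M$, such that $\beta(0) = x$, $\nu(\beta) = 0$, and the arcs $g \beta$ are pairwise disjoint, for $g \in F$.
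\end{lem}

\begin{proof}
We use the following fact \cite[Thm.~IV~4 and its corollaries]{HurewiczWallman}: in a connected manifold of dimension at least~$3$, the complement of any closed set of dimension at most~$1$ is dense and connected (hence, arcwise connected).

Let $F' = F^{-1} F \smallsetminus \{e\}$. The set of points that are fixed by some element of~$F'$ is closed, has dimension at most~$1$, and does not contain~$x$. By applying the above fact in each member of a chain of small balls that covers~$\alpha$, we may assume that $\alpha$ avoids this set. Then $\alpha$ can be subdivided into pieces that lie in small, connected, open sets $O_1, \ldots, O_L$, such that $g O_i \cap O_i = \emptyset$ for all $g \in F'$.

Let $x_0 = x$. Choose $x_i \in O_i \cap O_{i+1}$ for $0 < i < L$, and $x_L \in O_L$, so that these points are distinct, and no element of~$F'$ takes one of them to another. For $i = 1,\ldots,L$ in turn, choose an arc~$\beta_i$ in~$O_i$, from $x_{i-1}$ to~$x_i$, that avoids
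	$$ F' \cdot \bigl( \beta_1 \cup \cdots \cup \beta_{i-1} \cup \{x_0, \ldots, x_L\} \bigr) .$$
This is possible, because the displayed set is a finite union of arcs and points, and it does not contain $x_{i-1}$ or~$x_i$. (Note that $F'$ is symmetric, and the earlier arcs avoid $F' \cdot \{x_0,\ldots,x_L\}$.) The concatenation~$\beta$ of these arcs satisfies $g\beta \cap \beta = \emptyset$ for all $g \in F'$.

This condition is open, so we may replace $\beta$ with a nearby smooth embedding that starts at~$x$. In the coordinates of a tubular neighborhood, the arcs $t \mapsto (t, tv)$, for small~$v$, are uncountably many arcs close to~$\beta$, and any two of them meet only at~$x$. Since $\nu$ has no atoms, one of them has measure~$0$.
\end{proof}

We now slide a small piece of the measure along such an arc. The translates of the arc are treated in the same way, but the distance traveled tapers off slowly, so the resulting homeomorphism almost commutes with the action.

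\begin{lem} \label{Slide}
Let $S$ be a finite, symmetric subset of\/~$\Gamma$, let $U$ be a nonempty, open subset of~$M$, and let $\epsilon > 0$. There is a homeomorphism~$h$ of~$M$, such that
	\begin{enumerate}
	\item \label{Slide-close} $\dist( h s h^{-1} z, \, s z) < \epsilon$, for all $s \in S$ and $z \in M$,
	\item \label{Slide-small} $\nu \bigl( \{\, z : h(z) \neq z \,\} \bigr) < \epsilon$, and
	\item \label{Slide-U} $\nu \bigl( h^{-1}(U) \bigr) > 0$.
	\end{enumerate}
\end{lem}

\begin{proof}
Let $\alpha$ be a uniform path from~$x$ to a point of~$U$. Choose $R \in \integer^+$, such that $\dist \bigl( g \alpha(t), g \alpha(t') \bigr) < \epsilon/4$ for all $g \in \Gamma$, whenever $|t - t'| \le 1/R$. For $g$ in the subgroup generated by~$S$, let $|g|$ be the word length. Put
	$$ F = \{\, g : |g| \le R \,\} , \qquad \text{and} \qquad \tau(g) = 1 - |g|/R \quad \text{for $g \in F$} .$$
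Since $F$ is finite, the arc~$\beta$ of Lemma~\ref{Arc} can be chosen so close to~$\alpha$ that $\beta(1) \in U$, and
	\begin{equation} \label{betaSlow}
	\dist \bigl( g \beta(t), g \beta(t') \bigr) < \epsilon/2
	\qquad \text{for $g \in F$ and $|t - t'| \le 1/R$} .
	\end{equation}

Extend $\beta$ to a tubular neighborhood~$V$, with coordinates $(t,u)$, where $-\delta \le t \le 1 + \delta$ and $|u| \le \delta$. Let $\bar t$ be the point of $[0,1]$ that is nearest to~$t$. If $\delta$ is small enough, then the sets~$gV$ are pairwise disjoint (for $g \in F$), we have $\nu(V) < \epsilon/|F|$, and
	\begin{equation} \label{Thin}
	\dist \bigl( g (t,u), \, g \beta(\bar t\,) \bigr) < \epsilon/4
	\qquad \text{for $g \in F$ and $(t,u) \in V$} .
	\end{equation}
Let $\psi_\theta$ be the flow of the vector field $\chi \, \partial/\partial t$, where $\chi \colon M \to [0,1]$ is smooth, is equal to~$1$ on~$\beta$, and is supported in the interior of~$V$. Then $\psi_1(x) = \beta(1)$. Also, $\psi_\theta$ preserves~$u$, and changes~$t$ by at most~$|\theta|$. So (\ref{betaSlow}) and~(\ref{Thin}) imply
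	\begin{equation} \label{FlowSlow}
	\dist( g \psi_\theta v, \, g v) < \epsilon
	\qquad \text{for $g \in F$, $v \in V$, and $|\theta| \le 1/R$} .
	\end{equation}

Define $h$ to be $g \, \psi_{\tau(g)} \, g^{-1}$ on~$gV$, for each $g \in F$, and to be the identity everywhere else.

(\ref{Slide-close}) Suppose first that $z = gv$, where $v \in V$, and both $g$ and~$sg$ are in~$F$. Then
	$$ h s h^{-1} z = sg \, \psi_{\tau(sg) - \tau(g)} \, v .$$
Since $|\tau(sg) - \tau(g)| \le 1/R$, the desired inequality follows from~(\ref{FlowSlow}). Now, $h$ moves only points of the sets~$gV$ with $|g| < R$. So we are in the case just considered whenever $h$ moves either $z$ or~$sz$. If it moves neither, then $h s h^{-1} z = sz$.

(\ref{Slide-small}) Since $\nu$ is invariant, we have $\nu(FV) = |F| \, \nu(V) < \epsilon$.

(\ref{Slide-U}) We have $h(x) = \beta(1) \in U$, and $x$ is in the support of~$\nu$.
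\end{proof}

The remaining ingredient is classical.

\begin{thm}[Oxtoby--Ulam {\cite{OxtobyUlam}, \cite[\S3]{Fathi}}] \label{OU}
Let $M$ be a closed, connected manifold. If $\mu$ and~$\mu'$ are Borel probability measures on~$M$ that have no atoms, and are positive on every nonempty, open set, then some homeomorphism of~$M$ carries $\mu$ to~$\mu'$.
\end{thm}

\begin{proof}[Proof of Proposition~\ref{Spread}]
Let $U_1, U_2, \ldots$ be a base for the topology of~$M$ (consisting of nonempty sets), and let $S_1 \subseteq S_2 \subseteq \cdots$ be finite, symmetric sets whose union is~$\Gamma$. Starting with $\varphi_0 = \mathrm{id}$, let $\varphi_k = \varphi_{k-1} h_k$, where $h_k$ is obtained by applying Lemma~\ref{Slide} (for the original action) to the sets $S_k$ and $\varphi_{k-1}^{-1}(U_k)$, and a number~$\epsilon_k$. Note that
	$$ c_k = \nu \bigl( \varphi_k^{-1}(U_k) \bigr) > 0 .$$
We choose $\epsilon_k < 2^{-k}$ so small that
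	\begin{itemize}
	\item $\dist( \varphi_{k-1} z, \varphi_{k-1} z') < 2^{-k}$ whenever $\dist(z,z') < \epsilon_k$, and
	\item $\epsilon_k < 2^{-k} c_i$ for $1 \le i < k$.
	\end{itemize}

Let $\rho_k(g) = \varphi_k \, g \, \varphi_k^{-1}$. For $g \in S_k$, the uniform distance from $\rho_k(g)$ to $\rho_{k-1}(g)$ is at most~$2^{-k}$. Therefore $\rho_k(g)$ converges uniformly to a continuous map~$\rho(g)$, for every $g \in \Gamma$. Since each $\rho_k$ is an action, $\rho$ is an action (so each $\rho(g)$ is a homeomorphism).

By Lemma~\ref{Slide}(\ref{Slide-small}) and the Borel--Cantelli Lemma, there is a conull Borel set $X \subseteq M$, each point of which is fixed by all but finitely many~$h_k$. Since $\Gamma$ is countable, we may assume $X$ is $\Gamma$-invariant. For $z \in X$, the sequence $\varphi_k(z)$ is eventually constant; let $\varphi(z)$ be its eventual value. The Borel map $\varphi \colon X \to M$ is injective (because each $\varphi_k$ is injective), so it is a Borel isomorphism onto its image. Furthermore, for $g \in \Gamma$ and $z \in X$, we have
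	$$ \rho(g) \, \varphi(z) = \lim_{k \to \infty} \rho_k(g) \, \varphi_k(z) = \lim_{k \to \infty} \varphi_k(gz) = \varphi(gz) .$$
Hence, $\mu = \varphi_* \nu$ is a $\rho$-invariant probability measure with no atoms, and $\varphi$ is an isomorphism from the original action on $(M,\nu)$ to the action~$\rho$ on $(M,\mu)$.

If $z \in X \cap \varphi_i^{-1}(U_i)$, and $z$ is fixed by $h_k$ for all $k > i$, then $\varphi(z) = \varphi_i(z) \in U_i$. So
	$$ \mu(U_i) \ge c_i - \sum_{k > i} \epsilon_k \ge (1 - 2^{-i}) \, c_i > 0 .$$
Thus, Theorem~\ref{OU} provides a homeomorphism that carries $\mu$ to the volume. It conjugates $\rho$ to the desired action.
\end{proof}

Propositions~\ref{Model} and~\ref{Spread}, with $\nu$ the Haar measure on~$K$ and $x$ any point of~$K$, yield a volume-preserving action of~$\Gamma$ on~$S^d$ that is measurably isomorphic to the action on~$K$. It is faithful and ergodic, because $\Gamma$ is a dense subgroup of~$K$.

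Suppose this action preserves a metric that induces the topology of~$S^d$. Then the closure~$L$ of~$\Gamma$ in the isometry group is compact. Ergodicity implies that there is a dense orbit, so $L$ is transitive. The closure~$L_1$ of~$\Gamma_1$ has finite index in~$L$, and $S^d$ is connected, so $L_1$ is also transitive. Hence, the volume is the only $\Gamma_1$-invariant probability measure, so it is ergodic for~$\Gamma_1$. This is impossible, because $\Gamma_1$ is not ergodic on~$K$. Theorem~\ref{MAIN} is now proved.

\begin{proof}[Proof of Corollary~\ref{Lattices}]
The lattice $\Lambda$ is a finitely generated linear group in characteristic zero. Therefore, for all but finitely many primes~$p$, it has a torsion-free subgroup~$\Gamma$ of finite index that is residually a finite $p$-group \cite[Thm.~4.7 and Cor.~4.8]{Wehrfritz}. Choose such a prime with $p \ge N$, and let $K$ be the pro-$p$ completion of~$\Gamma$. Since $\Gamma$ is discrete and torsion-free, it acts freely and properly discontinuously on the symmetric space of~$G$, which is homeomorphic to~$\real^N$. We have $q = p$, so $(N-1)/(q-1) \le 1$. Hence, Theorem~\ref{MAIN} applies to every $d \ge N + 4$.
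\end{proof}

It remains to justify Remark~\ref{torsion}.

\begin{rem} \label{TorsionPf}
Keep the notation of the preceding proof. We may assume that $\Gamma$ is a proper, normal subgroup of~$\Lambda$. Let $c_1, \ldots, c_r$ be nontrivial elements that generate $\Lambda/\Gamma$. Since $\Lambda$ acts on the symmetric space, the standard action on~$B$ extends to~$\Lambda$.

Repeat the construction of Lemma~\ref{Plug}, but use $2r$ distinct \emph{constant} maps $f_1, \ldots, f_{2r}$, and let $\Lambda$ act trivially on the indices. After removing the interiors of the $2r$ small balls, we have an action of~$\Lambda$ on a ball~$P$ with $2r$~holes. Each boundary component is equivariantly identified with~$\partial B$, and conclusions (\ref{Plug-free}) and~(\ref{Plug-path}) of the lemma hold for the action of~$\Gamma$ on~$P$.

Let $\Lambda$ act diagonally on $P \times \Lambda/\Gamma$. For each $a \in \Lambda/\Gamma$ and $1 \le i \le r$, glue the boundary of the $i$th hole of $P \times \{a\}$ to the boundary of the $(r+i)$th hole of $P \times \{a c_i\}$, by the identity map of~$\partial B$. This gluing is equivariant, and the result is connected. Its boundary is $\partial B \times \Lambda/\Gamma \iso \Lambda \times_\Gamma \partial B$. Fill this in with $\Lambda \times_\Gamma B^+$, where $B^+$ is the northern hemisphere, with the action of Proposition~\ref{Model}.

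We obtain an action of~$\Lambda$ on a closed, connected $d$-manifold~$M$. By the Stable Homeomorphism Theorem \cite{Kirby}, $M$ is a connected sum of sphere bundles over the circle, so it has a smooth structure. Elements of $\Lambda \smallsetminus \Gamma$ have no fixed points, the fixed-point set of each nontrivial element of~$\Gamma$ lies in a finite union of arcs, and any two points are joined by a uniform path. Therefore Proposition~\ref{Spread} applies, with $\nu$ the invariant probability measure on $\Lambda \times_\Gamma K$. The action of~$\Lambda$ on this space is free and ergodic, so the resulting volume-preserving action on~$M$ is faithful and ergodic.
\end{rem}

\end{document}
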